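\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\CH}{\mathrm{CH}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\La}{{\textstyle\bigwedge}}

\begin{document}

\title{Non-smoothable cycles algebraically equivalent to zero}
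\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that smoothability of algebraic cycles is not preserved by algebraic equivalence. For every $c\geq 2$, we construct an abelian variety of dimension $8c-4$ with a cycle of codimension $c$ which is algebraically equivalent to zero, but no nonzero multiple of which is rationally equivalent to a combination of smooth subvarieties. This dimension is optimal up to a constant factor. For $c=2$ we reach the least possible dimension, which is $6$. In the other direction, we extend Kleiman's smoothing theorem in codimension $3$ from dimension $7$ to dimension $9$.
\end{abstract}

\maketitle

\section{Introduction}

All varieties in this paper are complex, and subvarieties are closed and irreducible.

\subsection{Smoothability of algebraically trivial cycles}

Let $X$ be a smooth projective variety of dimension $n$. We write $\CH^c(X)_{\sm}\subseteq\CH^c(X)$ for the subgroup generated by smooth subvarieties, and call its elements smoothable. Borel and Haefliger \cite{BH} asked whether every cycle is smoothable up to homological equivalence. Below the middle dimension, Koll\'ar and Voisin \cite{KV}, extending work of Hironaka \cite{Hir}, prove that $\CH^c(X)_{\sm}=\CH^c(X)$. Huang \cite{Huang} lifts their theorem to algebraic cobordism. If multiples are allowed, an older result reaches slightly further.

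\begin{thm}[{\cite[Theorem 5.8]{Kle}}]\label{Kleiman}
If $n\leq 2c+1$, then $(c-1)!\,z$ is smoothable for every $z\in\CH^c(X)$.
\end{thm}

Non-smoothable cycles were found by Hartshorne, Rees and Thomas \cite{HRT}, Debarre \cite{Deb}, Benoist and Debarre \cite{BD}, and Benoist \cite{Ben}. In each of these works the obstruction is a congruence on the cohomology class of the cycle. Benoist and Voisin \cite{BV} show that topology gives no obstruction with rational coefficients. They also show that Hartshorne's conjecture on complete intersections would nevertheless produce cycles with no smoothable multiple. We refer to \cite{Bourbaki} for a survey.

The theorems of Kleiman, Koll\'ar--Voisin and Huang concern Chow groups and their refinements, which are much larger than cohomology. It is therefore natural to ask whether smoothability depends only on the discrete invariants of a cycle. The test case is the group $\CH^c(X)_{\alg}$ of cycles algebraically equivalent to zero. This group is divisible, so by Theorem \ref{Kleiman} all its elements are smoothable when $n\leq 2c+1$. Our main theorem shows that this fails in a range which is also linear in $c$.

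\begin{thm}[Theorem \ref{main}]\label{intro main}
Suppose that $c\geq 2$ and $n\geq 8c-4$, or that $c=2$ and $n\geq 6$. Then there is a smooth projective variety $X$ of dimension $n$ such that the image of
\[
\CH^c(X)_{\alg}\longrightarrow \bigl(\CH^c(X)/\CH^c(X)_{\sm}\bigr)\otimes\bbQ
\]
has uncountable dimension. In particular, some cycle algebraically equivalent to zero has no smoothable nonzero multiple. For $n=8c-4$, and for $(c,n)=(2,6)$, one can take $X$ to be a simple abelian variety.
\end{thm}

The obstruction is an Abel--Jacobi invariant. It is invisible in cohomology, and even in complex cobordism (Corollary \ref{cobordism}). Letting the cycle vary over a curve turns it into a cohomological obstruction in one dimension more. Thus \cite[Question 0.1]{BV} also has a negative answer in dimension $8c-3$ (Corollary \ref{homological}).

We complement Theorem \ref{intro main} with a positive result beyond the range of Theorem \ref{Kleiman}. According to \cite[\S 0.6]{Bourbaki}, that range had not been enlarged since 1969.

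\begin{thm}[Theorem \ref{Pfaffian}]\label{intro Pfaffian}
If $n\leq 9$, then $2z$ is smoothable for every $z\in\CH^3(X)$. In particular, every element of $\CH^3(X)_{\alg}$ is smoothable.
\end{thm}

Let $n(c)$ be the least dimension of a smooth projective variety with a non-smoothable algebraically trivial cycle of codimension $c\geq 2$. The three theorems give
\[
n(2)=6,\qquad 10\leq n(3)\leq 20,\qquad 2c+2\leq n(c)\leq 8c-4 .
\]
The same bounds hold for the least dimension in which some cycle of codimension $c$ has no smoothable nonzero multiple. We do not determine $n(c)$ for $c\geq 3$.

\subsection{The strategy of Debarre and Benoist--Debarre}

Like \cite{Deb,BD}, we work on a simple abelian variety $A$. There, smooth subvarieties of small codimension are controlled by the following results of Hartshorne and Sommese.

\begin{thm}[{\cite{Har,Som}; see \cite[\S 3.3]{BD}}]\label{Sommese}
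Let $Z$ be a smooth subvariety of codimension $c$ in a simple abelian variety $A$ of dimension $n$. Then the normal bundle of $Z$ is ample, and $H^i(A,\bbZ)\to H^i(Z,\bbZ)$ is bijective for $i\leq n-2c$.
\end{thm}

For large $n$, the Chern classes of the normal bundle therefore come from $A$. In codimension $2$, Serre's construction extends the normal bundle itself. The papers \cite{Deb,BD} then derive congruences for $[Z]$ from the Riemann--Roch theorem and from complex cobordism. We keep the first step, but congruences say nothing about a divisible group.

\subsection{Extending the arguments to families of subvarieties}

We replace the congruences by a quadratic relation of holomorphic nature. Chern classes can be contracted with vector fields. We show that the double contractions of the Chern classes of a vector bundle satisfy an identity which depends only on its rank (Proposition \ref{identity}). It follows from the Cayley--Hamilton theorem for the Atiyah class \cite{Ati}, and from a vanishing which reflects the Bianchi identity for that class (compare \cite{Kap}).

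We apply this to the normal bundle of a one-parameter family of smooth subvarieties of $A$. One vector field is a translation, and the other moves the parameter. Neither is tangent to the family, and for $c\geq 3$ we do not know that the normal bundle extends to $A$. We get around this by restricting to the locus where one field is tangent to first order and the other to second order. This locus has codimension at most $3c$ in the subvariety, and a Lefschetz theorem shows that no information is lost on it. The outcome is a quadratic equation for the derivative of the Abel--Jacobi map of the family (Proposition \ref{relation}).

To draw a linear consequence from this equation, we take for $A$ an abelian variety attached to a cyclic cover of $\bbP^1$. It contains a Hodge structure $W\subset H^{2c-1}(A,\bbQ)$ of Weil type, which has rank one over a cyclotomic field. By a construction of Schoen \cite{Sch}, there are families of cycles on $A$ whose Abel--Jacobi invariants move in the direction of $W$ (Proposition \ref{cycles}). For families of smooth subvarieties this cannot happen.

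\begin{thm}[Theorem \ref{Weil component}]
Let $C$ be a smooth projective curve, and let $\cZ\subset A\times C$ be a subvariety of codimension $c$ whose general fiber over $C$ is smooth. Then the component of $[\cZ]$ in $H^1(C,\bbQ)\otimes W$ is zero.
\end{thm}

Indeed, the equation says that the product of two Galois conjugates of this component vanishes. Theorem \ref{intro main} follows, because the Hilbert scheme of $A$ has countably many components.

\subsection{Organization of the article}

Section \ref{section Weil} constructs $A$ and $W$, and collects the facts we need on their Hodge theory. Section \ref{section Chern} proves the quadratic relation, first for a vector bundle and then for a family of smooth subvarieties. Section \ref{section smoothing} proves Theorems \ref{intro Pfaffian} and \ref{intro main}.

\section{Generalities on abelian varieties of Weil type}\label{section Weil}

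\subsection{Cyclic covers of the line}\label{construction}

Fix $c\geq 2$ and put $m=2c-1$. Let $N=16$. When $c=2$, we also allow $N=5$. Define integers $a_1,\dots,a_{m+2}$ with sum zero by
\[
a=(1,-1,\dots,1,-1,\,1,1,-2),
\]
where the pair $(1,-1)$ occurs $c-1$ times. For very general $x_1,\dots,x_{m+2}\in\bbC$, let $D$ be the smooth projective model of the curve
\[
y^N=\prod_i(x-x_i)^{a_i}.
\]
For $j\in(\bbZ/N)^\times$, let $H_j\subset H^1(D,\bbC)$ be the eigenspace on which $\zeta\in\mu_N$ acts by $\zeta^j$. The sum $H=\bigoplus_jH_j$ is the complexification of a rational Hodge substructure. We let $A$ be an abelian variety whose $H^1(A,\bbQ)$ is this substructure. It is a vector space over $K=\bbQ(\mu_N)$.

None of the $ja_i$ is divisible by $N$. By the Chevalley--Weil formula, the two Hodge numbers of $H_j$ are $-1+\sum_i\langle\pm ja_i/N\rangle$, where $\langle\cdot\rangle$ is the fractional part. Hence $\dim H_j=m$, and these Hodge numbers are $c-1$ and $c$ in some order. The dimension of $A$ is $8c-4$ if $N=16$, and $6$ if $N=5$.

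Let $w_j$ be a generator of $\La^mH_j\subset H^m(A,\bbC)$. The $w_j$ span the complexification of a Hodge substructure
\[
W=\La^m_KH^1(A,\bbQ)\subset H^{2c-1}(A,\bbQ)
\]
of type $\{(c,c-1),(c-1,c)\}$, which has dimension one over $K$. The other summands $\bigotimes_j\La^{k_j}H_j$ of $H^m(A,\bbC)$ add up to a complementary rational Hodge substructure. Components in $W$ are always taken with respect to this decomposition.

The polarization identifies $H_{-j}$ with the dual of $H_j$. So the group
\[
G=\prod_{j\in(\bbZ/N)^\times/\pm1}\SL(H_j)
\]
acts on $H$, and on $H^*(A,\bbC)=\La^*H$.

\begin{lem}\label{monodromy}
The group $G$ fixes the Hodge classes of $A$, and preserves the complexification of every rational Hodge substructure of $H^k(A,\bbQ)$. The abelian variety $A$ is simple.
\end{lem}

\begin{proof}
Let $\Gamma$ be the Zariski closure of the monodromy group acting on $H$ as the $x_i$ vary. Since $D$ is very general, $\Gamma^0$ is contained in the derived group of the complex Mumford--Tate group of $A$ \cite[Theorem 1]{And}. For the first assertion, it thus suffices to show that $\Gamma^0=G$.

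Both Hodge numbers of $H_j$ are positive, and $2j\neq0$. By \cite[Theorem 5.1.1]{Roh}, the image of $\Gamma^0$ in $\mathrm{GL}(H_j)$ is then $\SL(H_j)$. If $\Gamma^0\neq G$, the Goursat--Kolchin--Ribet lemma \cite[Proposition 1.8.2]{Katz} gives $j'\neq\pm j$ such that $H_{j'}$ is a twist of $H_j$ or of its dual by a character of $\Gamma$. Now let two branch points with exponents $1$ and $-2$ turn around each other. The monodromy on $H_j$ is a complex reflection with eigenvalues $(\zeta^j,1,\dots,1)$, for a primitive $N$-th root of unity $\zeta$ independent of $j$ \cite[\S 9]{DM}. As $m\geq3$, comparing eigenvalues gives $j'=\pm j$, a contradiction.

The $G$-modules $H_j$ are irreducible and pairwise non-isomorphic, again because $m\geq 3$. So a Hodge substructure of $H^1(A,\bbQ)$ complexifies to a sum of some of the $H_j$. These are permuted transitively by the Galois group. Hence $A$ is simple.
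\end{proof}

\subsection{Hodge substructures of level one}\label{projection}

Since $\varphi(N)\geq4$, we can fix $j'\neq\pm j$ in $(\bbZ/N)^\times$ such that $h^{1,0}(H_j)=h^{1,0}(H_{j'})=c-1$. Then $w_j$ and $w_{j'}$ have type $(c-1,c)$. Let
\[
\rho:H^*(A,\bbC)=\La^*H\longrightarrow\La^*(H_j\oplus H_{j'})
\]
be the ring homomorphism which kills the other eigenspaces. It is $G$-equivariant and preserves Hodge types.

\begin{lem}\label{rho}
The homomorphism $\rho$ has the following properties.
\begin{enumerate}
\item It kills every Hodge class of degree $2k$ with $1\leq k\leq c$.
\item Let $L\subset H^{2k-1}(A,\bbQ)$ be a Hodge substructure of type $\{(k,k-1),(k-1,k)\}$. Then $\rho(L_\bbC)=0$ if $2\leq k<c$, and $\rho(L_\bbC)\subseteq\bbC w_j\oplus\bbC w_{j'}$ if $k=c$.
\end{enumerate}
\end{lem}

\begin{proof}
The $G$-module $V_{s,t}=\La^sH_j\otimes\La^tH_{j'}$ is irreducible, and it is trivial exactly when $s,t\in\{0,m\}$. Since $m$ is odd and $2k<2m$, there are no invariants in degree $2k$. This proves (1).

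In (2), the space $\rho(L_\bbC)$ is a $G$-submodule of $\bigoplus_{s+t=2k-1}V_{s,t}$. As $s+t\leq m$, the nontrivial summands are pairwise non-isomorphic. So $\rho(L_\bbC)$ is the sum of some of them and of a subspace of the invariants. The largest and smallest holomorphic degrees occurring in $V_{s,t}$ differ by
\[
\min(s,m-s)+\min(t,m-t).
\]
This number must be at most $1$ for a summand which meets $\rho(L_\bbC)$. Since $s+t$ is odd and $3\leq s+t\leq m$, the only possibilities are $(s,t)=(m,0)$ and $(s,t)=(0,m)$.
\end{proof}

\subsection{Algebraic cycles on $A$}

The next result is an odd-degree form of Schoen's construction \cite{Sch}. We recall the argument.

\begin{prop}\label{cycles}
There are a smooth projective curve $C_0$ and a subvariety $\cZ_0\subset A\times C_0$ of codimension $c$ whose class has a nonzero component in $H^1(C_0,\bbQ)\otimes W$.
\end{prop}

\begin{proof}
Let $\xi\in H_j^{\otimes m}\subset H^m(D^m,\bbC)$ be a nonzero alternating tensor. The projection $H^1(D)\to H^1(A)$ is induced by a divisor class on $D\times A$. Take its $m$-th tensor power and restrict to the diagonal of $A^m$. This gives an algebraic correspondence which sends $\xi$ to a nonzero multiple of $w_j$. So it suffices to show that $\xi$ comes from the $H^1$ of a curve by a complex linear combination of algebraic correspondences.

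Let $\Delta\subset\mu_N^m$ be the kernel of the product map. The class $\xi$ is invariant under $\Delta\rtimes\mathfrak S_m$, so it comes from the quotient $U=D^m/(\Delta\rtimes\mathfrak S_m)$. This quotient is the normal cyclic cover of $\mathrm{Sym}^m\bbP^1=\bbP^m$ obtained by extracting an $N$-th root of $\prod_i\ell_i^{a_i}$. Here $\ell_i$ is the linear form which evaluates a binary form of degree $m$ at $x_i$. Any $m+1$ of the $\ell_i$ are independent, so after rescaling them we may assume that $\sum_i\ell_i=0$.

Putting $\ell_i=z_i^N$ defines a finite surjection onto $U$ from the Fermat variety
\[
F=\Bigl\{\sum_iz_i^N=0\Bigr\}\subset\bbP^{m+1}.
\]
The class on $U$ pulls back to the eigenspace $V(ja)\subset H^m(F,\bbC)$ for the character $ja$ of $\mu_N^{m+2}$. Hence the cycle $F\times_UD^m$ sends an element of $V(ja)$ to $\xi$.

Suppose that a character is the juxtaposition of two characters $b$ and $b'$, each with nonzero entries adding up to zero. By the inductive structure of Fermat varieties, its eigenspace is the image of $V(b)\otimes V(b')(-1)$ under an algebraic correspondence \cite[Theorem II]{Shi}. The eigenspace $V(j,-j)$ lies in the $H^0$ of a finite set, and $V(j,j,-2j)$ lies in the $H^1$ of the Fermat curve $C_0$. Applying this $c-1$ times, we see that $V(ja)$ comes from $H^1(C_0,\bbC)$.

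Thus a complex linear combination of subvarieties of codimension $c$ in $A\times C_0$ has a nonzero component in $H^1(C_0)\otimes W_\bbC$. One of these subvarieties does as well.
\end{proof}

\section{Contractions of Chern classes}\label{section Chern}

\subsection{A quadratic relation}

Let $g:Y\to M$ be a morphism of smooth varieties, and let $u,v\in H^0(Y,g^*T_M)$. For $x\in H^q(M,\Omega^p_M)$, we define
\[
x(u,v)\in H^q(Y,\Omega_Y^{p-2})
\]
as follows. Pull $x$ back to $H^q(Y,g^*\Omega_M^p)$, apply the contraction $\iota_v\iota_u$, and then apply the natural map $\pi:g^*\Omega^*_M\to\Omega^*_Y$. We say that $v$ is \emph{integrable to second order} if $g$ extends to a morphism $Y\times\Spec(\bbC[s]/s^3)\to M$ whose derivative in $s$ is $v$.

For a vector bundle $E$ on $M$, we view the Chern classes $c_k$ in $H^k(M,\Omega^k_M)$. We write $p_k$ for the $k$-th Newton polynomial in the Chern classes, that is, the $k$-th power sum of the Chern roots. All cohomology groups in this subsection may be taken in the analytic sense.

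\begin{prop}\label{identity}
Suppose that $E$ has rank $r\geq2$ and that $v$ is integrable to second order. Then
\begin{equation}\label{eq identity}
\sum_{k=2}^{r}\frac{(-1)^k}{\binom{2r-k}{2}}\;c_k(u,v)\cdot p_{2r-k}(u,v)=0\quad\text{in } H^{2r}(Y,\Omega_Y^{2r-4}).
\end{equation}
\end{prop}

\begin{proof}
Let $\Theta$ be the curvature of a Chern connection on $E$, normalized so that $\det(1+\Theta)$ is the total Chern form. Then $p_k$ is represented by $\tr(\Theta^k)$. Pull $\Theta$ back to a $\bar\partial$-closed $(0,1)$-form on $Y$ with values in $\End(g^*E)\otimes g^*\Omega_M$. Its entries have even total degree, so they commute, and the Cayley--Hamilton theorem gives
\begin{equation}\label{CH}
\sum_{k=0}^r(-1)^kc_k(\Theta)\,\Theta^{r-k}=0.
\end{equation}

Consider the algebra $\bigoplus_{p,q}H^q(Y,\End(g^*E)\otimes\Omega_Y^p)$, graded by total degree. Its trace satisfies $\tr(xx')=(-1)^{|x||x'|}\tr(x'x)$. It contains the odd classes $\alpha=[\iota_u\Theta]$ and $\beta=[\iota_v\Theta]$, and the even class $R=[\pi\Theta]$. We use two facts about them.

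First, $R$ commutes with $\alpha$ and $\beta$. Indeed, $\pi\Theta$ is a constant multiple of the curvature of the induced connection $\nabla$ on $g^*E$. For a $\bar\partial$-closed form $\omega$ with values in $\End(g^*E)$, the commutator of this curvature with $\omega$ is $\bar\partial\nabla^{1,0}\omega$.

Second, $\beta^2=0$. Up to a constant, $\beta$ is the Kodaira--Spencer class of the first order deformation of $g^*E$ obtained by moving $g$ along $v$. By hypothesis, this deformation extends to second order, and $\beta^2$ is the obstruction to such an extension.

Put $y=\beta\alpha-\alpha\beta$. The contractions are odd derivations, and $\iota_v\iota_u\Theta=0$. The first fact therefore gives
\begin{equation}\label{powers}
[\pi\iota_u\Theta^i]=i\,\alpha R^{i-1},\qquad [\pi\iota_v\Theta^i]=i\,\beta R^{i-1},\qquad [\pi\iota_v\iota_u\Theta^i]=\tbinom i2\,yR^{i-2}.
\end{equation}
We claim that, for all $i\geq0$,
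\begin{equation}\label{traces}
\tr(\alpha yR^i)=\tr(\beta yR^i)=\tr(y^2R^i)=0.
\end{equation}
The first two equalities hold because $\tr(\alpha\beta\alpha R^i)=\tr(\alpha^2\beta R^i)$ and $\tr(\beta\alpha\beta R^i)=\tr(\beta^2\alpha R^i)$. For the third, write
\[
y^2=\beta\alpha\beta\alpha+\alpha\beta\alpha\beta-\alpha\beta^2\alpha-\beta\alpha^2\beta .
\]
After multiplication by $R^i$, the traces of the first two terms are opposite. The third term is zero. Finally $\tr(\beta\alpha^2\beta R^i)=-\tr(\beta^2\alpha^2R^i)=0$.

Now apply $\pi\iota_v\iota_u$ to \eqref{CH}, pass to cohomology, multiply by $yR^{r-2}$, and take the trace. By \eqref{powers} and \eqref{traces}, every term in which a contraction falls on $\Theta^{r-k}$ disappears. What remains is
\[
\sum_{k=0}^r(-1)^kc_k(u,v)\,\tr(yR^{2r-k-2})=0.
\]
The terms with $k\leq 1$ vanish for degree reasons. By \eqref{powers}, we have $\tr(yR^{i-2})=p_i(u,v)/\binom i2$ for $i\geq2$. This gives \eqref{eq identity}.
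\end{proof}

\subsection{A Lefschetz theorem for zero loci}

The loci to which we apply Proposition \ref{identity} may be singular and of excess dimension. We therefore need the following variant of Sommese's theorem on zero loci. The proof is the usual one (see \cite[Theorem 7.1.1]{Laz}), with Artin vanishing in place of Morse theory.

\begin{lem}\label{weak Lefschetz}
Let $Z$ be a smooth projective variety of dimension $d$. Let $Y\subseteq Z$ be a reduced closed subscheme which is locally the zero set of $e$ functions. Let $Y'\subseteq Y$ be the zero set of a section $\sigma$ of an ample vector bundle $E$ of rank $c$ on $Y$. Then $H^i(Y,\bbQ)\to H^i(Y',\bbQ)$ is injective for $i\leq d-e-c$.
\end{lem}

\begin{proof}
Put $U=Y\setminus Y'$. The section $\sigma$ induces a section of the ample line bundle $\cO(1)$ on the bundle $\bbP(E)$ of rank one quotients. The complement $U'$ of its zero set is affine, and it is a Zariski locally trivial $\mathbb A^{c-1}$-bundle over $U$.

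Locally, $U'$ is the zero set of $e$ functions on a smooth variety of dimension $d+c-1$. Hence $\bbQ_{U'}[d+c-1-e]$ lies in ${}^pD^{\geq0}$. Artin vanishing gives $H^i_c(U',\bbQ)=0$ for $i<d+c-1-e$; see \cite[\S4.1]{BBD} for both statements. Thus $H^i_c(U,\bbQ)\cong H^{i+2c-2}_c(U',\bbQ)$ vanishes for $i\leq d-e-c$. The lemma follows from the exact sequence of the pair $(Y,Y')$.
\end{proof}

\subsection{Families of smooth subvarieties}\label{families}

In this subsection, $A$ is any simple abelian variety, of dimension $n$, and $c\geq 2$. Let $C$ be a smooth projective curve. Let $\cZ\subset A\times C$ be a subvariety of codimension $c$ which dominates $C$, with smooth connected general fiber. Choose a nonempty affine open subset $T\subset C$ over which $\cZ$ is smooth, and which carries a nowhere vanishing vector field $u$. We write $\cZ_T$ for the part of $\cZ$ over $T$, and $\mathcal N$ for its normal bundle in $A\times T$.

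\begin{lem}\label{Chern classes}
Suppose that $n\geq4c$. For $1\leq k\leq c$, there is a Hodge class $\gamma_k\in H^{2k}(A\times C,\bbQ)$ whose restriction to $H^k(\cZ_T,\Omega^k_{\cZ_T})$ is $c_k(\mathcal N)$. One can take $\gamma_c=[\cZ]$.
\end{lem}

\begin{proof}
The last assertion is the self-intersection formula. By Theorem \ref{Sommese} and the Leray spectral sequences over $T$, the map $H^{2k}(A\times T,\bbQ)\to H^{2k}(\cZ_T,\bbQ)$ is bijective. It is thus an isomorphism of mixed Hodge structures.

Let $\overline\cZ\to\cZ$ be a resolution which is an isomorphism over $T$. Then $c_k(\mathcal N)$ is the restriction of an algebraic class $x$ on $\overline\cZ$. So it is a Hodge class in the weight $2k$ part of $H^{2k}(\cZ_T,\bbQ)$. This part is a quotient of the polarizable Hodge structure $H^{2k}(A\times C,\bbQ)$. Hence $c_k(\mathcal N)$ lifts to a Hodge class $\gamma_k$.

The class $x-\gamma_k|_{\overline\cZ}$ has type $(k,k)$ and dies in $H^{2k}(\cZ_T,\bbQ)$. By \cite[Corollaire 8.2.8]{Del}, it is a sum of Gysin images of classes of type $(k-1,k-1)$ on resolutions of the components of $\overline\cZ\setminus\cZ_T$. Such images also die in $H^k(\cZ_T,\Omega^k_{\cZ_T})$.
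\end{proof}

Let $\delta$ be the $1$-form on $T$ with $\delta(u)=1$. For $t\in T$, the Hodge decomposition and restriction to the fiber $A_t=A\times\{t\}$ give a ring homomorphism
\[
H^*(A\times C,\bbC)\longrightarrow\bigoplus_{p,q}H^q(A_t,\Omega^p_{A\times T}|_{A_t})=H^*(A,\bbC)\oplus\delta\wedge H^*(A,\bbC),\qquad x\longmapsto x_t.
\]
We regard $u$, and any $v\in\Lie(A)$, as vector fields on $A\times T$. We put
\[
x(u,v)=\iota_v\iota_ux_t\in H^*(A,\bbC),
\]
in agreement with the previous notation for the inclusion $A_t\subset A\times T$.

\begin{prop}\label{relation}
Suppose that $n\geq8c-4$, or that $c=2$ and $A$ is the sixfold of Section \ref{construction}. After a finite base change of $C$ and after shrinking $T$, there are Hodge classes $\gamma_k\in H^{2k}(A\times C,\bbQ)$, $1\leq k\leq c$, with $\gamma_c=[\cZ]$, such that
\begin{equation}\label{eq relation}
\sum_{k=2}^{c}\frac{(-1)^k}{\binom{2c-k}{2}}\;\gamma_k(u,v)\cdot p_{2c-k}(u,v)=0\quad\text{in } H^{2c}(A,\Omega_A^{2c-4})
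\end{equation}
for all $t\in T$ and $v\in\Lie(A)$. Here $p_i$ is the $i$-th Newton polynomial in $\gamma_1,\dots,\gamma_c$.
\end{prop}

\begin{proof}
Suppose first that $n\geq8c-4$, and take the classes $\gamma_k$ of Lemma \ref{Chern classes}. Fix $t$ and $v$. Let $Z\subset A$ be the fiber of $\cZ$ over $t$. Then $\mathcal N|_Z$ is the normal bundle of $Z$, so it is ample by Theorem \ref{Sommese}.

Let $I$ be the ideal sheaf of $\cZ_T$. The maps $f\mapsto u(f)$ and $f\mapsto v(f)$ on $I$ define sections of $\mathcal N$. Let $Y_1\subseteq Z$ be the zero set of the first, and let $Y_2\subseteq Y_1$ be the zero set of the second, with their reduced structures. For $f\in I$, both $f$ and $v(f)$ vanish on $Y_2$. By the Leibniz rule, $f\mapsto v(v(f))|_{Y_2}$ is then linear over functions, and defines a section of $\mathcal N|_{Y_2}$. Let $Y_3\subseteq Y_2$ be its zero set. Let $Y$ be the disjoint union of resolutions of the irreducible components of $Y_3$.

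Apply Lemma \ref{weak Lefschetz} with $e=0$, $e=c$ and $e=2c$. It shows that $H^i(Z,\bbQ)\to H^i(Y_3,\bbQ)$ is injective for $i\leq n-4c$. By Theorem \ref{Sommese}, so is $H^i(A,\bbQ)\to H^i(Y_3,\bbQ)$. This map has the same kernel as $H^i(A,\bbQ)\to H^i(Y,\bbQ)$, by \cite[Proposition 8.2.7]{Del}. Since $4c-4\leq n-4c$, we conclude that
\begin{equation}\label{injective}
H^{2c}(A,\Omega_A^{2c-4})\longrightarrow H^{2c}(Y,\Omega_Y^{2c-4})\quad\text{is injective.}
\end{equation}

Let $g:Y\to\cZ_T$ be the natural map. By construction, $u$ and $v$ define sections of $g^*T_{\cZ_T}$. Translation by $sv$ gives a morphism $Y\times\Spec(\bbC[s]/s^3)\to A\times T$. It pulls back $f\in I$ to
\[
g^*f+s\,g^*v(f)+\tfrac12s^2g^*v(v(f))=0,
\]
so it factors through $\cZ_T$. Thus $v$ is integrable to second order, and Proposition \ref{identity} applies to $\mathcal N$. By Lemma \ref{Chern classes}, the left side of \eqref{eq identity} is the pullback to $Y$ of the left side of \eqref{eq relation}. We conclude by \eqref{injective}.

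Suppose now that $c=2$ and that $A$ is the sixfold of Section \ref{construction}. As in \cite{Deb,BD}, we use Serre's construction. Let $Z$ be the geometric generic fiber of $\cZ\to C$, and view $A$ over the same algebraically closed field. By Theorem \ref{Sommese} and the Lefschetz principle, $\Pic(A)\to\Pic(Z)$ is bijective. So the determinant of the normal bundle of $Z$ is the restriction of a line bundle $L$ on $A$.

Since $L|_Z$ is ample, $c_1(L)\neq0$. As $A$ is simple, $L$ is nondegenerate. By Lemma \ref{monodromy}, the class $c_1(L)$ is a combination of the components of the polarization in $H_1\otimes H_{-1}$ and $H_2\otimes H_{-2}$. Its Hermitian form is therefore an orthogonal sum of two definite forms of rank $3$. The index of $L^{-1}$ is thus $0$, $3$ or $6$, and $H^2(A,L^{-1})=0$ by \cite[\S16]{Mum}. Serre's construction now exhibits $Z$ as the zero scheme of a section of a bundle of rank $2$.

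After a finite base change and after shrinking $T$, this bundle spreads out to a bundle $E$ on $A\times T$ with $c_2(E)=[\cZ_T]$. Put $\gamma_2=[\cZ]$, and let $\gamma_1$ be the class of an extension of $\det E$ to $A\times C$. Then \eqref{eq relation} is Proposition \ref{identity} for the bundle $E$ and the inclusion $A_t\subset A\times T$. The field $v$ is integrable to second order by translation.
\end{proof}

\section{Abel--Jacobi invariants and smoothability of cycles}\label{section smoothing}

\subsection{The Weil component of a family}

We return to the abelian variety $A$ and the Hodge structure $W$ of Section \ref{construction}.

\begin{thm}\label{Weil component}
Let $C$ be a smooth projective curve. Let $\cZ\subset A\times C$ be a subvariety of codimension $c$ whose general fiber over $C$ is smooth or empty. Then the component of $[\cZ]$ in $H^1(C,\bbQ)\otimes W$ is zero.
\end{thm}

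\begin{proof}
Cycles supported in fibers over $C$ have no component in $H^1(C)\otimes H^{2c-1}(A)$. So we may assume that $\cZ$ dominates $C$. The component in question is compatible with pushforward and pullback along finite maps of curves, and pullback is injective. By Stein factorization we may assume that the general fiber is connected, and we may make the base change of Proposition \ref{relation}. Let $T$, $u$ and $\gamma_k$ be as in that proposition.

Write the component as $\sum_i\omega_i\otimes w_i$, with $\omega_i\in H^1(C,\bbC)$. Let $j,j'$ and $\rho$ be as in Section \ref{projection}. Since $w_j$ and $w_{j'}$ have type $(c-1,c)$, the classes $\omega_j$ and $\omega_{j'}$ are holomorphic $1$-forms.

Fix $t\in T$, and write $(\gamma_k)_t=\gamma_k^0+\delta\wedge\eta_k$. Here $\gamma_k^0$ is a Hodge class on $A$. The class $\eta_k$ lies in the complexification of the image of $H_1(C,\bbQ)$ under $\gamma_k$. That image is a Hodge substructure of $H^{2k-1}(A,\bbQ)$ of type $\{(k,k-1),(k-1,k)\}$. Extend $\rho$ by $\rho(\delta)=\delta$. Lemma \ref{rho} gives
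\[
\rho((\gamma_k)_t)=\delta\wedge\rho(\eta_k)\quad(1\leq k\leq c),\qquad \rho(\eta_k)=0\quad(2\leq k<c),
\]
and
\[
\rho(\eta_c)=\lambda w_j+\lambda'w_{j'},
\]
where $\lambda$ and $\lambda'$ are the values at $t$ of $\omega_j(u)$ and $\omega_{j'}(u)$. Since $\delta\wedge\delta=0$, all products of two of the classes $\rho((\gamma_k)_t)$ vanish. Newton's formula then gives $\rho((p_c)_t)=(-1)^{c-1}c\,\delta\wedge\rho(\eta_c)$.

Choose $v\in\Lie(A)=(H^{1,0})^\vee$ which is nonzero on $H_j^{1,0}$ and on $H_{j'}^{1,0}$, and zero on the other eigenspaces. This is possible because $c-1\geq1$. Then $\iota_v$ commutes with $\rho$. When we apply $\rho$ to \eqref{eq relation}, only the term $k=c$ survives, and we get
\[
(\lambda\,\iota_vw_j+\lambda'\,\iota_vw_{j'})^2=0.
\]
The forms $\iota_vw_j\in\La^{m-1}H_j$ and $\iota_vw_{j'}\in\La^{m-1}H_{j'}$ are nonzero and decomposable, of even degree $m-1\geq2$. So they commute, their squares are zero, and their product is not. Hence $\lambda\lambda'=0$.

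This holds for every $t\in T$, so one of $\omega_j$ and $\omega_{j'}$ is zero. Pair $\sum_i\omega_i\otimes w_i$ with any class in $H_1(C,\bbQ)$. We obtain an element of $W\cong K$ which vanishes under one complex embedding of $K$, and is therefore zero.
\end{proof}

\begin{cor}\label{homological}
The class of $\cZ_0$ in $H^{2c}(A\times C_0,\bbQ)$ is not a rational combination of classes of smooth subvarieties.
\end{cor}

\begin{proof}
By generic smoothness, Theorem \ref{Weil component} applies to every smooth subvariety of codimension $c$ in $A\times C_0$. We conclude by Proposition \ref{cycles}.
\end{proof}

\subsection{Smoothing cycles of codimension three}

The following proof is Kleiman's, with Pfaffian loci in place of determinantal loci.

\begin{thm}\label{Pfaffian}
Let $X$ be a smooth projective variety of dimension at most $9$. Then
\[
2\,\CH^3(X)\subseteq\CH^3(X)_{\sm}\qquad\text{and}\qquad\CH^3(X)_{\alg}\subseteq\CH^3(X)_{\sm}.
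\]
\end{thm}

\begin{proof}
Let $Z\subset X$ be a subvariety of codimension $3$, and let $h$ be the class of a very ample line bundle $\cO(1)$. Take a finite locally free resolution of $\cO_Z$ in which every term but the last is a sum of powers of $\cO(1)$. Add trivial summands to the last term, and twist it. We obtain a globally generated bundle $E$ of odd rank $r\geq3$, whose class in $K_0(X)$ is $\pm[\cO_Z(l)]$ plus a combination of powers of $\cO(1)$, for some $l$.

The total Chern class of $\cO_Z(l)$ is $1+2[Z]$ up to terms of codimension at least $4$ \cite[Example 15.3.1]{Ful}. Hence
\[
c_1(E)\in\bbZ h,\qquad c_2(E)\in\bbZ h^2,\qquad c_3(E)\in\pm2[Z]+\bbZ h^3 .
\]

A general section of the globally generated bundle $\La^2E$ is a skew map $E^\vee\to E$ which is transverse to the stratification by rank. Its corank is odd, and the locus where the corank is at least $k$ is empty or has codimension $\binom k2$. Since $\dim X<\binom52$, corank $5$ does not occur. So the locus $Z'$ of corank $3$ is closed and smooth. Its class in $\CH^3(X)$ is $c_1(E)c_2(E)-c_3(E)$, by \cite{JLP,HT} (see \cite[Example 14.4.11]{Ful}).

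Therefore $2[Z]\in\pm[Z']+\bbZ h^3$, and $h^3$ is smoothable by Bertini's theorem. The second inclusion follows from the first, since $\CH^3(X)_{\alg}$ is divisible.
\end{proof}

\subsection{Non-smoothable cycles}

The projection $H^{2c-1}(A,\bbQ)\to W$ is a morphism of Hodge structures. Let $W_\bbZ$ be the image of the integral lattice, and consider the complex torus
\[
B=W_\bbC/(F^cW_\bbC+W_\bbZ).
\]
The Abel--Jacobi map induces a homomorphism
\[
\Phi:\CH^c(A)_{\hom}\longrightarrow B
\]
on homologically trivial cycles. Let $\cZ$ be a cycle of codimension $c$ on $A\times C$, for a smooth projective curve $C$. Then $t\mapsto\Phi(\cZ_t-\cZ_{t_0})$ induces a morphism of complex tori $J(C)\to B$. Its effect on $H_1$ is the component of $[\cZ]$ in $H^1(C,\bbQ)\otimes W$ \cite[\S12.1]{Voi}. So the map is constant if and only if this component is zero.

\begin{prop}\label{countable}
The group $\Phi\bigl(\CH^c(A)_{\hom}\cap\CH^c(A)_{\sm}\bigr)$ is countable, whereas $\Phi(\CH^c(A)_{\alg})$ contains a subtorus of positive dimension.
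\end{prop}

\begin{proof}
The second assertion follows from Proposition \ref{cycles}.

The smooth subvarieties of codimension $c$ form an open subscheme of the Hilbert scheme of $A$, with countably many irreducible components. Choose a subvariety $Z_\nu$ in each component. Any $Z$ in the same component is joined to $Z_\nu$ by an irreducible curve in that component. Normalize and compactify this curve, and apply Theorem \ref{Weil component} to the closure of the universal family. We get $\Phi(Z-Z_\nu)=0$.

Hence a smoothable homologically trivial cycle has the same image under $\Phi$ as some homologically trivial integral combination of the $Z_\nu$. There are countably many such combinations.
\end{proof}

\begin{cor}\label{cobordism}
Let $d=\dim A-c$. There is a class in the algebraic cobordism group $\Omega_d(A)$ which vanishes in $MU_{2d}(A)$, and no nonzero multiple of which is a combination of classes of smooth subvarieties.
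\end{cor}

\begin{proof}
Let $S\to\cZ_0$ be a resolution, and let $S_t$ and $S_{t_0}$ be two smooth fibers of $S\to C_0$. The class $[S_t\to A]-[S_{t_0}\to A]$ vanishes in complex cobordism by Ehresmann's theorem. Only countably many points of $B$ have a nonzero multiple in the countable group of Proposition \ref{countable}. For very general $t$, the image of our class in $\CH^c(A)$ is sent by $\Phi$ to none of them. Finally, the map $\Omega_d(A)\to\CH^c(A)$ preserves classes of smooth subvarieties.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{main}
Suppose that $c\geq2$ and $n\geq8c-4$, or that $c=2$ and $n\geq6$. Let $A$ be the simple abelian variety of Section \ref{construction}, with $N=16$ in the first case and $N=5$ in the second. Put $X=A\times\bbP^{\,n-\dim A}$. Then the image of $\CH^c(X)_{\alg}$ in
\[
\bigl(\CH^c(X)/\CH^c(X)_{\sm}\bigr)\otimes\bbQ
\]
has uncountable dimension.
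\end{thm}

\begin{proof}
By Proposition \ref{countable}, the group $\CH^c(A)_{\alg}/(\CH^c(A)_{\alg}\cap\CH^c(A)_{\sm})$ surjects onto the quotient of an uncountable subgroup of $B$ by a countable subgroup. Multiplication by a nonzero integer has finite fibers on $B$. So this quotient has uncountable rank, which proves the theorem for $X=A$.

In general, consider the restriction $\CH^c(X)\to\CH^c(A)$ to a fiber $A\times\{p\}$. It does not depend on $p$, and it is a left inverse of the pullback. By generic smoothness, it sends smoothable classes to smoothable classes. Hence the pullback embeds $\CH^c(A)/\CH^c(A)_{\sm}$ into $\CH^c(X)/\CH^c(X)_{\sm}$. It also preserves algebraic equivalence, so the result for $X$ follows from the result for $A$.
\end{proof}

\begin{thebibliography}{HRT74}

\bibitem[And92]{And} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992), 1--24.

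\bibitem[Ati57]{Ati} M. F. Atiyah, \emph{Complex analytic connections in fibre bundles}, Trans. Amer. Math. Soc. 85 (1957), 181--207.

\bibitem[BBD82]{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[Ben24a]{Ben} O. Benoist, \emph{On the subvarieties with nonsingular real loci of a real algebraic variety}, Geom. Topol. 28 (2024).

\bibitem[Ben24b]{Bourbaki} O. Benoist, \emph{Smoothing low-dimensional algebraic cycles (after Koll\'ar and Voisin)}, S\'eminaire Bourbaki, expos\'e 1228, arXiv:2407.04000.

\bibitem[BD23]{BD} O. Benoist and O. Debarre, \emph{Smooth subvarieties of Jacobians}, \'Epijournal G\'eom. Alg\'ebrique, special volume in honour of Claire Voisin (2023), Article 2.

\bibitem[BV25]{BV} O. Benoist and C. Voisin, \emph{On the smoothability problem with rational coefficients}, Rend. Lincei Mat. Appl. 36 (2025), 393--408; arXiv:2405.12620.

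\bibitem[BH61]{BH} A. Borel and A. Haefliger, \emph{La classe d'homologie fondamentale d'un espace analytique}, Bull. Soc. Math. France 89 (1961), 461--513.

\bibitem[Deb95]{Deb} O. Debarre, \emph{Sous-vari\'et\'es de codimension $2$ d'une vari\'et\'e ab\'elienne}, arXiv:alg-geom/9412005.

\bibitem[Del74]{Del} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974), 5--77.

\bibitem[DM86]{DM} P. Deligne and G. D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986), 5--89.

\bibitem[Ful98]{Ful} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[HT84]{HT} J. Harris and L. W. Tu, \emph{On symmetric and skew-symmetric determinantal varieties}, Topology 23 (1984), 71--84.

\bibitem[Har71]{Har} R. Hartshorne, \emph{Ample vector bundles on curves}, Nagoya Math. J. 43 (1971), 73--89.

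\bibitem[HRT74]{HRT} R. Hartshorne, E. Rees and E. Thomas, \emph{Nonsmoothing of algebraic cycles on Grassmann varieties}, Bull. Amer. Math. Soc. 80 (1974), 847--851.

\bibitem[Hir68]{Hir} H. Hironaka, \emph{Smoothing of algebraic cycles of small dimensions}, Amer. J. Math. 90 (1968), 1--54.

\bibitem[Hua26]{Huang} C. Huang, \emph{Smoothing low-dimensional cycles in algebraic cobordism}, arXiv:2605.04347.

\bibitem[JLP81]{JLP} T. J\'ozefiak, A. Lascoux and P. Pragacz, \emph{Classes of determinantal varieties associated with symmetric and skew-symmetric matrices}, Izv. Akad. Nauk SSSR Ser. Mat. 45 (1981), 662--673.

\bibitem[Kap99]{Kap} M. Kapranov, \emph{Rozansky--Witten invariants via Atiyah classes}, Compositio Math. 115 (1999), 71--113.

\bibitem[Kat90]{Katz} N. M. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Studies 124, Princeton University Press, 1990.

\bibitem[Kle69]{Kle} S. L. Kleiman, \emph{Geometry on Grassmannians and applications to splitting bundles and smoothing cycles}, Publ. Math. IH\'ES 36 (1969), 281--297.

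\bibitem[KV24]{KV} J. Koll\'ar and C. Voisin, \emph{Flat pushforwards of Chern classes and the smoothability of cycles below the middle dimension}, arXiv:2311.04714.

\bibitem[Laz04]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[Mum70]{Mum} D. Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.

\bibitem[Roh09]{Roh} J. C. Rohde, \emph{Cyclic coverings, Calabi--Yau manifolds and complex multiplication}, Lecture Notes in Math. 1975, Springer, 2009.

\bibitem[Sch88]{Sch} C. Schoen, \emph{Hodge classes on self-products of a variety with an automorphism}, Compositio Math. 65 (1988), 3--32.

\bibitem[Shi79]{Shi} T. Shioda, \emph{The Hodge conjecture for Fermat varieties}, Math. Ann. 245 (1979), 175--184.

\bibitem[Som82]{Som} A. J. Sommese, \emph{Complex subspaces of homogeneous complex manifolds II. Homotopy results}, Nagoya Math. J. 86 (1982), 101--129.

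\bibitem[Voi02]{Voi} C. Voisin, \emph{Hodge theory and complex algebraic geometry I}, Cambridge University Press, 2002.

\end{thebibliography}

\end{document}
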